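\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\triv}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
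\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A short proof of the parity theorem for abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dokchitser and Maistret proved the parity conjecture for semistable principally polarised abelian surfaces, subject to finiteness of the Tate--Shafarevich group and, for Jacobians, to good ordinary reduction above 2. We give a short proof of their theorem, in which one identity between Galois cochains replaces the case-by-case study of genus 2 curves. For semistable varieties that are ordinary above 2, the argument works in every dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $A$ be an abelian variety over a number field $K$. Its global root number $w_{A/K}=\prod_v w_{A/K_v}$ is the expected sign in the functional equation of $L(A/K,s)$. Read modulo 2, the Birch--Swinnerton-Dyer rank formula therefore becomes a statement that makes no mention of $L$-functions:

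\begin{conjecture}[Parity conjecture]
$(-1)^{\rk(A/K)}=w_{A/K}$.
\end{conjecture}

The \emph{2-parity conjecture} is the same equality with the $2^\infty$-Selmer rank $\rk_2(A/K)$ in place of the Mordell--Weil rank. The two ranks agree when $\sha_{A/K}[2^\infty]$ is finite. This article gives a new proof of the main theorem of Dokchitser and Maistret, \cite[Thm.\ 1.2]{DM}.

\begin{theorem}[=Theorem \ref{thm:surfaces}]\label{intro:surfaces}
Let $A$ be a principally polarised abelian surface over a number field $K$, with $\sha_{A/K(A[2])}[p^\infty]$ finite for $p=2,3,5$. Suppose that either
\begin{itemize}
\item $A$ is the Jacobian of a semistable curve of genus 2 whose reduction at every place above 2 is good and ordinary, or
\item $A$ is semistable and is not the Jacobian of a curve of genus 2.
\end{itemize}
Then $(-1)^{\rk(A/K)}=w_{A/K}$.
\end{theorem}

The second case is a known result on elliptic curves. The first reduces, by an induction argument, to the 2-parity conjecture for Jacobians with a Richelot isogeny, and this is where the difficulty lies. In \cite{DM} it is handled by an eleven-term product of Hilbert symbols, found by computer. The resulting local formula is checked on 48 configurations of roots at odd places and on further ones at real and 2-adic places, and is then extended by global approximation. We prove the following more general statement directly.

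Call a semistable abelian variety \emph{ordinary} at $v$ if the abelian part of its reduction at $v$ is ordinary.

\begin{theorem}[=Theorem \ref{thm:2parity}]\label{intro:2parity}
Let $A$ be a semistable principally polarised abelian variety over a number field $K$, ordinary at all places above 2. If $A[2]$ has a Galois-stable maximal isotropic subgroup $W$, then $(-1)^{\rk_2(A/K)}=w_{A/K}$.
\end{theorem}

The proof uses the duality theorems of Galois cohomology and the standard description of semistable Tate modules and their root numbers. It needs no curves, Tamagawa numbers or classification of reduction types. The induction argument then gives:

\begin{theorem}[=Theorem \ref{thm:parity}]\label{intro:parity}
Let $A$ be a semistable principally polarised abelian variety over a number field $K$, ordinary at all places above 2, and let $F=K(A[2])$. If $\sha_{A/F}[p^\infty]$ is finite for every prime $p$ dividing $2[F:K]$, then $(-1)^{\rk(A/K)}=w_{A/K}$.
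\end{theorem}

\subsection{The error term}

Theorem \ref{intro:2parity} is proved in two steps. The first (Theorem \ref{thm:formula}) is a descent computation, which gives
$$
 (-1)^{\rk_2(A/K)}\,w_{A/K}=(-1)^{\sum_v k_vn_v+\int\kappa}.
$$
Here $v$ runs over the real and 2-adic places, $n_v$ is the local degree and $k_v$ is the dimension of a certain subspace of $W$. The error term $\int\kappa\in\F_2$ is the global invariant of an explicit 3-cocycle $\kappa$. It appears because the Cassels--Tate pairings attached to $A$ and $A/W$ need not be alternating.

The second step (Theorem \ref{thm:error}) is the new one. Let $b$ and $c$ be the 1-cocycles that describe the 2-torsion of $A$ and of $A/W$ as extensions built from $W$ and its dual. Their values are symmetric matrices over $\F_2$. We show that $\kappa$ is the coboundary of $\tr\wedge^2(bc)$ plus a correction made from determinants modulo 4. This cochain is unramified at odd places, whatever the reduction type. At the real and 2-adic places it contributes the Hilbert symbol $(-1,-1)_v^{k_v}=(-1)^{k_vn_v}$, so the two terms in the exponent cancel.

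\subsection{Earlier work}

The analogue of Theorem \ref{intro:2parity} for odd $p$ is due to Coates, Fukaya, Kato and Sujatha \cite{CFKS}; for elliptic curves with a 2-isogeny see \cite[\S5]{DD11}. Gehrunger \cite{Geh} has recently removed the hypothesis at 2 from Theorem \ref{intro:surfaces}. His proof takes the local theorem of \cite{DM} as its main input, and we do not recover his extension. His introduction also reports recent work on the finiteness of $\sha$, the rank formula and the functional equation, none of which is used here. Our proof bypasses the Hilbert symbol formula \cite[Conj.\ 1.14]{DM} and makes no claim about it.

Several tools are borrowed. The complexes of \S\ref{s:selmer} are a version of Nekov\'a\v r's Selmer complexes \cite{Nek}, with local conditions of Greenberg's type. Lemmata \ref{lem:wu} and \ref{lem:bockstein} adapt to them a theorem of Poonen and Stoll \cite{PS}; see also Morgan and Smith \cite{MS}. The proofs of these two lemmata follow the topological arguments of Browder \cite{Bro} and Lusztig, Milnor and Peterson \cite{LMP}, with the torsor of theta characteristics \cite{PR} in the role of the Wu class. Morgan \cite{Mor} used explicit cochains to localise the sum of two Poonen--Stoll invariants, in his case for a pair of quadratic twists. The induction argument is due to T.~and V.~Dokchitser \cite[App.\ B]{DM}.

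\subsection{Overview}

In \S\ref{s:notation} we fix notation and state the standard results that we need, and in \S\ref{s:selmer} we set up the Selmer complexes. The two steps above are carried out in \S\ref{s:parity} and \S\ref{s:error}, and the main theorems are deduced in \S\ref{s:global}. Appendix \ref{s:appendix} contains a proof of the induction step, so that no result of \cite{DM} is assumed.

\section{Notation and background}\label{s:notation}

\subsection{General notation}

In \S\ref{s:notation}--\ref{s:error}, $A/K$ and $W$ are as in Theorem \ref{intro:2parity}, and $g=\dim A$. A place is \emph{odd} if it is finite and does not divide 2. We write

\smallskip
\begin{tabular}{ll}
$S$ & the set of real places, 2-adic places and places of bad reduction\\
$G$ & the Galois group of the maximal extension of $K$ unramified outside $S$\\
$G_v$ & the absolute Galois group of $K_v$, with a fixed map $G_v\to G$\\
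$I_v$ & the inertia group, with $I_v=G_v$ for real $v$\\
$n_v$ & $[K_v:\Q_2]$ for $v\mid 2$, and $1$ for real $v$\\
$r_\C$ & the number of complex places of $K$\\
$T$, $\omega$ & the 2-adic Tate module of $A$ and its Weil pairing $T\times T\to\Z_2(1)$\\
$\chi$ & the 2-adic cyclotomic character\\
$\mu$ & $\Q_2(1)/\Z_2(1)$, whose 2-torsion subgroup is identified with $\F_2$\\
$M^*$ & $\Hom(M,\F_2)$, for a module $M$ killed by 2.
\end{tabular}

\subsection{Local structure of the Tate module}

\begin{lemma}\label{lem:local}
For each $v\in S$ there is a saturated isotropic $G_v$-submodule $U_v\subset T$ with the following properties.
\begin{enumerate}
\item If $v$ is odd, then $I_v$ acts trivially on $U_v^\perp$ and on $T/U_v$.
\item If $v$ is real or 2-adic, then $U_v=U_v^\perp$, and $I_v$ acts by $\chi$ on $U_v$ and trivially on $T/U_v$.
\item $w_{A/K_v}=(-1)^{t_v}$, where $t_v$ is the rank of $(T/U_v^\perp)^{G_v}$.
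\item If $v\mid2$, then the image of $H^1(G_v,U_v)$ and the Kummer image of $A(K_v)$ span the same subspace of $H^1(G_v,T)\otimes\Q_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For odd $v$ take the Tate module of the toric part of the reduction. Then $U_v^\perp=T^{I_v}$ by the orthogonality theorem \cite[Exp.\ IX]{SGA7}, and (1) follows. For $v\mid2$ take the Tate module of the formal group, which is of multiplicative type and of height $g$ because $A$ is ordinary. For real $v$ take the $(-1)$-eigenspace of complex conjugation. In these two cases $U_v$ has rank $g$ and $I_v$ acts on it by $\chi$. Since $\chi^2\ne\chi$ on $I_v$, it is isotropic, and (2) follows.

For real $v$ we have $t_v=g$ and $w_{A/K_v}=(-1)^g$. For finite $v$, the root number is $-1$ to the power of the split toric rank \cite[Prop.\ 3.23]{DD09}. If $v$ is odd, $T/U_v^\perp=\Hom(U_v,\Z_2(1))$ is the character group of the torus tensored with $\Z_2$. If $v\mid2$, it is an extension of this by the Tate module of an abelian variety over the residue field, on which Frobenius has no eigenvalue 1. This proves (3).

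The points of the formal group have finite index in $A(K_v)$, so in (4) the second subspace lies in the first. The first is isotropic for the Tate pairing and the second is its own annihilator, so they are equal.
\end{proof}

Complex places have root number $(-1)^g$, so
\begin{equation}\label{eq:root}
 w_{A/K}=(-1)^{gr_\C+\sum_{v\in S}t_v}.
\end{equation}
The group $H^1(G_v,T)$ is finite for $v\nmid2$. Hence $\rk_2(A/K)$ is the dimension of the space of classes in $H^1(G,T)\otimes\Q_2$ that lie in the subspace (4) at every $v\mid2$.

\subsection{Cochains}

We shall use a different basis of $T$ at each place, so we work with one base point for each $v\in S$. Let $E=S\times G$, with $G$ acting by left multiplication. Let $C^n(M)$ be the group of continuous $G$-equivariant maps $E^{n+1}\to M$. We abbreviate $a(s_i,s_j,\dots)$ to $a_{ij\dots}$, so that for instance
$$
 (da)_{012}=a_{12}-a_{02}+a_{01},\qquad (a\cup u)_{0123}=\langle a_{01},u_{123}\rangle
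$$
for a given pairing $\langle\,,\rangle$ on the coefficients. Pulling back along $G_v\to E$, $\sigma\mapsto(v,\sigma)$, gives a map $a\mapsto a|_v$ to the homogeneous cochain complex $C(G_v,M)$.

Pullback along the projection $E\to G$ is a homotopy equivalence $C(G,M)\to C(M)$ that commutes with cup products and restrictions. So $C(M)$ may be used in place of the usual complex. Its advantage is that
\begin{equation}\label{eq:C0}
 C^0(M)=\bigoplus\nolimits_{v\in S}C^0(G_v,M).
\end{equation}

\subsection{Global duality}

Let $M$ be a finite $G$-module killed by 2. Besides Tate's local duality and local Euler characteristic formula, we use the following; see \cite[Thm.\ I.4.10]{Mil} and \cite[8.6.7, 8.6.10, 8.7.9]{NSW}.

\begin{itemize}
\item[(D1)] A class in $H^3(G,\mu)$ that vanishes at the real places is zero. The invariants $\inv_v$, $v\in S$, of a class in $H^2(G,\mu)$ add up to zero.

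\item[(D2)] (Poitou--Tate) Let $u\in C^2(M)$ be a cocycle with $u|_v=du_v$ for all $v\in S$. For a cocycle $a\in C^1(M^*)$ write $a\cup u=d\eps$ with $\eps\in C^2(\mu)$. Then
$$
 a\mapsto\sum\nolimits_{v\in S}\inv_v(\eps|_v+a|_v\cup u_v)
$$
is a linear form on $H^1(G,M^*)$. If it is zero, then $u=du'$ for some $u'$ such that every $u'|_v-u_v$ is a coboundary. (This is the duality between $\sha^1$ and $\sha^2$, followed by exactness in the middle of the nine-term sequence.)

\item[(D3)] (Greenberg--Wiles) Let $\Sel(M)\subset H^1(G,M)$ be cut out by subspaces $\cL_v\subset H^1(G_v,M)$ for $v\in S$, and $\Sel(M^*)$ by their annihilators. Then
\begin{multline*}
 (\dim\Sel(M)-\dim M^G)-(\dim\Sel(M^*)-\dim (M^*)^G)\\
 =-r_\C\dim M+\sum\nolimits_{v\in S}(\dim\cL_v-\dim M^{G_v}).
\end{multline*}
\end{itemize}

\section{Selmer complexes}\label{s:selmer}

\subsection{Admissible cochains}

Each of our coefficient modules $M$ carries $G_v$-submodules $M_v^{++}\subset M_v^+$ for $v\in S$. The quotient $M_v^+/M_v^{++}$ is unramified for odd $v$ and zero for the other $v$. They are defined as follows.
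\begin{itemize}
\item For $T$ they are $U_v\subset U_v^\perp$. Subquotients of $T$ get the induced filtration.
\item For $M^*$ they are the annihilators of $M_v^+$ and $M_v^{++}$.
\item For the targets of pairings, $M=\Z_2(1)$, $\mu$ or $\F_2$, we put $M_v^{++}=0$. We put $M_v^+=M$ for odd $v$ and $M_v^+=0$ otherwise.
\end{itemize}

\begin{definition}
A cochain in $C^n(G_v,M)$ is \emph{admissible} if its values lie in $M_v^+$ and its reduction modulo $M_v^{++}$ factors through $(G_v/I_v)^{n+1}$. These cochains form a subcomplex $C_v^+(M)$, and we write $C_v^-(M)$ for the quotient complex. A cochain $a\in C^n(M)$ is admissible if every $a|_v$ is. Such cochains form a complex $C_f(M)$, with cohomology $H^n_f(M)$. For finite $M$ killed by 2, put
$$
 h(M)=\dim H^1_f(M)-\dim H^0_f(M).
$$
\end{definition}

Pairing the values of two admissible cochains, by $\omega$ or by $M^*\times M\to\F_2$, gives an admissible cochain.

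Admissible cochains lift along a surjection $M\to N$, with $N$ finite, that is surjective on both steps of each filtration. Indeed, a cochain is freely determined by its values on the tuples whose first entry lies in $S\times\{1\}$. On such tuples inside $\{v\}\times G$, compose it with a set-theoretic section that takes $N_v^+$ into $M_v^+$ and cosets of $N_v^{++}$ into cosets of $M_v^{++}$. On the others use any section. So $H^n_f$ has the usual long exact sequences.

A diagram chase using \eqref{eq:C0} gives the exact sequence
\begin{multline}\label{eq:seq}
 0\to H^0_f(M)\to M^G\to\bigoplus_{v\in S}H^0(C_v^-(M))\xrightarrow{\ d\ }H^1_f(M)\\
 \to H^1(G,M)\to\bigoplus_{v\in S}H^1(C_v^-(M)).
\end{multline}
In particular $H^1_f(M)$ is finite for finite $M$, and $H^1_f(T)$ is finitely generated. Take $M=T$. Then $T^G=0$, and the kernel of the last map has rank $\rk_2(A/K)$. Also $H^0(C_v^-(T))=(T/U_v^\perp)^{G_v}$, because $I_v$ acts trivially on $T/U_v$. Thus $\rk H^1_f(T)=\rk_2(A/K)+\sum t_v$, and \eqref{eq:root} gives
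\begin{equation}\label{eq:goal}
 (-1)^{\rk_2(A/K)}\,w_{A/K}=(-1)^{\rk H^1_f(T)+gr_\C}.
\end{equation}

\subsection{Duality}

The complex $C_v^+(\mu)$ is either zero or computes the cohomology of $G_v/I_v\simeq\hat\Z$, so it is exact in degrees $\ge2$. We may therefore regard $\inv_v$ as a map on $H^2(C_v^-(\mu))=H^2(G_v,\mu)$.

\begin{definition}\label{def:trace}
Let $k\in C^3_f(\mu)$ be a cocycle. It vanishes at the real places, so by (D1) $k=d\eps$ for some $\eps\in C^2(\mu)$. Each $\eps|_v$ is a cocycle in $C_v^-(\mu)$, and we set
$$
 \textstyle\int k=\sum_{v\in S}\inv_v(\eps|_v).
$$
By (D1) this does not depend on $\eps$. It is zero if $\eps$ can be chosen admissible. When $k$ takes values in $\F_2$ we view $\int k\in\frac12\Z/\Z$ as an element of $\F_2$.
\end{definition}

\begin{lemma}\label{lem:duality}
Let $M$ be a subquotient of $T$ killed by 2.
\begin{enumerate}
\item The pairing $\int a\cup u$ embeds $H^2_f(M)$ in the dual of $H^1_f(M^*)$.
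\item $h(M)+h(M^*)\equiv r_\C\dim M+\sum_v n_v\dim M_v^+\pmod 2$, where $v$ runs over the real and 2-adic places.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i=0,1,2$, the cup product and $\inv_v$ give a perfect pairing
\begin{equation}\label{eq:localdual}
 H^{2-i}(C_v^-(M^*))\times H^i(C_v^+(M))\to\F_2.
\end{equation}
For real $v$ this holds because $G_v$ acts trivially on $M_v^+$ and $H^*(G_v,\F_2)$ is a polynomial ring on a class of degree 1. For finite $v$ the five lemma reduces it to the three graded pieces of $M$. For $M_v^{++}$ it is Tate duality, and for $M/M_v^+$ both complexes are zero. For $M_v^+/M_v^{++}$ it is Tate duality together with the fact that the unramified classes in $H^1$ are exact annihilators of each other.

(1) Let $u$ be an admissible 2-cocycle orthogonal to $H^1_f(M^*)$. Pair it with the classes coming from $H^0(C_v^-(M^*))$ in \eqref{eq:seq}. By \eqref{eq:localdual} we find that $u|_v=du_v$ with $u_v$ admissible. The linear form of (D2) then takes the value $\int a\cup u=0$ on admissible $a$. By \eqref{eq:seq} it is the pullback of a linear form on $\bigoplus H^1(C_v^-(M^*))$. By \eqref{eq:localdual} we can therefore make it zero by adding admissible cocycles to the $u_v$. Now (D2) gives $u=du'$ with $u'|_v=u_v+dm_v$. The $m_v$ define an element $m\in C^0(M)$ by \eqref{eq:C0}, and $u$ is the coboundary of the admissible cochain $u'-dm$.

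(2) Let $\cL_v$ be the image of $H^1(C_v^+(M))$ in $H^1(G_v,M)$. By \eqref{eq:localdual}, its annihilator is the corresponding subspace for $M^*$. Write $h^i_v=\dim H^i(C_v^+(M))$. The long exact sequence of $C_v^+(M)\subset C(G_v,M)$ and \eqref{eq:localdual} give
$$
 \dim\cL_v-\dim M^{G_v}+\dim H^0(C_v^-(M))=h^1_v-h^0_v,\qquad \dim H^0(C_v^-(M^*))=h^2_v.
$$
Combining these with \eqref{eq:seq} and (D3), we get
$$
 h(M)-h(M^*)=-r_\C\dim M-\sum\nolimits_{v\in S}(h^0_v-h^1_v+h^2_v).
$$
For odd $v$ the summand is 0, since finite 2-groups have trivial Euler characteristic over both $G_v$ and $G_v/I_v$. For $v\mid2$ it is $-n_v\dim M_v^+$, and for real $v$ it is $\dim M_v^+$.
\end{proof}

We also need the usual homotopy for commuting a cup product. For a 1-cochain $a$ and a 2-cocycle $u$, put $(a\circ u)_{012}=\langle a_{02},u_{012}\rangle$. The cocycle relation for $u$ gives
\begin{equation}\label{eq:cup1}
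\begin{aligned}
 d(a\circ u)_{0123}&=\langle a_{13}-a_{03},u_{123}\rangle+\langle a_{03}-a_{02},u_{012}\rangle\\
 &=\langle (da)_{013}-a_{01},u_{123}\rangle+\langle a_{23}-(da)_{023},u_{012}\rangle.
\end{aligned}
\end{equation}
In particular $\int a\cup u=\int u\cup a$ for admissible cocycles with coefficients killed by 2.

\section{Parity of the $2^\infty$-Selmer rank}\label{s:parity}

\subsection{Frames}

Let $L\subset T$ be the preimage of $W\subset T/2T$. Then $W=L/2T$, and $\omega$ identifies $T/L\simeq 2T/2L$ with $W^*$. We have two extensions
\begin{equation}\label{eq:ext}
 0\to W\to T/2T\to W^*\to0,\qquad 0\to W^*\to L/2L\to W\to0.
\end{equation}
The form $\frac12\omega$ is perfect on $L$. Replacing $(T,L,\omega)$ by $(L,2T,\frac12\omega)$ interchanges the two extensions.

\begin{definition}
A \emph{frame} is a basis $e_1,\dots,e_g,e'_1,\dots,e'_g$ of $T$ that is symplectic with respect to some generator of $\Z_2(1)$ and has all $e_i\in L$. We write $X$ for the span of the $e_i$ and $Y$ for that of the $e'_i$, so that
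$$
 T=X\oplus Y,\qquad L=X\oplus2Y.
$$
The frame is \emph{adapted} to $v$ if some of its vectors form a basis of $U_v$.
\end{definition}

\begin{lemma}
For every $v\in S$ there is a frame adapted to $v$.
\end{lemma}

\begin{proof}
Identify $\Z_2(1)$ with $\Z_2$. Take a primitive vector $e\in U_v$, or any primitive vector if $U_v=0$. If $e\in L$, put $e_1=e$ and choose $e'_1$ with $\omega(e_1,e'_1)=1$. If $e\notin L$, put $e'_1=e$ and choose $e_1\in L$ with $\omega(e_1,e'_1)=1$; this is possible as $W=W^\perp$. Let $T'$ be the orthogonal complement of $e_1,e'_1$. As $U_v$ and $W$ are isotropic,
$$
 U_v=\Z_2e\oplus(U_v\cap T'),\qquad W=\F_2e_1\oplus(W\cap T'/2T').
$$
Now repeat the construction in $T'$.
\end{proof}

An adapted frame shows that the sequences \eqref{eq:ext} are exact on each step of the filtrations. We therefore have connecting maps
$$
 \delta_T:H^1_f(W^*)\to H^2_f(W),\qquad \delta_L:H^1_f(W)\to H^2_f(W^*).
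$$

\begin{notation}
Fix an adapted frame for each $v\in S$, and attach its translate by $\sigma$ to the point $(v,\sigma)\in E$. Write $X_i,Y_i$ for the summands attached to the point $s_i$. Then $Y_i$ splits the first extension in \eqref{eq:ext} and $X_i$ splits the second. The differences of the splittings at $s_0$ and $s_1$ are 1-cocycles
$$
 b_{01}:W^*\to W,\qquad c_{01}:W\to W^*.
$$
These maps are symmetric, because the splittings are isotropic. Their diagonals are the 1-cocycles $x\in C^1(W)$ and $y\in C^1(W^*)$ defined by
$$
 \langle x_{01},\eta\rangle=\langle b_{01}\eta,\eta\rangle,\qquad
 \langle\xi,y_{01}\rangle=\langle\xi,c_{01}\xi\rangle\qquad(\xi\in W,\ \eta\in W^*).
$$
Finally, define $\kappa\in C^3(\F_2)$ by
$$
 \kappa_{0123}=\langle x_{23},c_{01}x_{12}\rangle+\langle b_{23}y_{12},y_{01}\rangle.
$$
\end{notation}

\begin{remark}\label{rmk:graded}
The frames at the points $(v,\sigma)$ with $\sigma\in G_v$ are all adapted to $v$. So the projections and splittings that they define preserve the filtrations at $v$. The induced maps on graded pieces depend only on the bases that these frames induce on $U_v$, $U_v^\perp/U_v$ and $T/U_v^\perp$. For odd $v$ these bases depend only on $\sigma I_v$, by Lemma \ref{lem:local}(1).
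\end{remark}

Consider the quadratic forms on $T/2T$ given by $q_i(\xi+\eta)=\omega(\xi,\eta)$ for $\xi\in X_i$, $\eta\in Y_i$. Their polar form is $\omega$, and
\begin{equation}\label{eq:q}
 q_0+q_1=\omega(x_{01},\,\cdot\,).
\end{equation}
At the points of Remark \ref{rmk:graded} they vanish on $U_v$, and the forms that they induce on $U_v^\perp/U_v$ depend only on $\sigma I_v$. Hence $x$ is admissible, and by symmetry so is $y$.

Lift $x_{01}$ using the splitting at $s_0$, and $y_{01}$ using the splitting at $s_1$. These lifts are admissible by Remark \ref{rmk:graded}. Their coboundaries, which represent $\delta_Lx$ and $\delta_Ty$, are $c_{01}x_{12}$ and $b_{12}y_{01}$. So $\kappa$ is an admissible cocycle, and
\begin{equation}\label{eq:kappa}
 \textstyle\int\kappa=\int\delta_Lx\cup x+\int y\cup\delta_Ty.
\end{equation}

\subsection{Bockstein forms}

For $r\ge1$ let $Z_r$ be the image of $H^1_f(T/2^rT)$ in $H^1_f(T/2T)$. Its elements are represented by cochains $a\in C^1_f(T)$ with $da=2^ru$ for a cocycle $u\in C^2_f(T)$. For two such pairs $(a,u)$ and $(a',u')$, set
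$$
 \textstyle B_r(a,a')=\int(a\cup u'\bmod2)\in\F_2 .
$$

\begin{lemma}\label{lem:wu}
$B_r$ is a symmetric bilinear form on $Z_r$. It is alternating for $r\ge2$, and $B_1(a,a)=B_1(x,a)$.
\end{lemma}

\begin{proof}
We have $d(a\cup a')=2^r(u\cup a'-a\cup u')$. Divide by $2^{r+1}$, project to $\mu$ and apply $\int$. This gives $B_r(a,a')=\int u\cup a'=B_r(a',a)$. The value depends only on the class in $Z_r$ of the first argument, so the same is true of the second.

Put $\theta_{0123}=\omega(u_{013},u_{123})-\omega(u_{023},u_{012})$. As $\omega$ is alternating, \eqref{eq:cup1} reads $d(a\circ u)=-a\cup u-u\cup a+2^r\theta$. Hence
$$
 d(2^{-r}a\cup a+a\circ u)=-2\,a\cup u+2^r\theta .
$$
Dividing by 4 and projecting to $\mu$, we get $B_r(a,a)=2^{r-1}\int(\theta\bmod2)$. This is zero for $r\ge2$.

Now work modulo 2 and apply $q_0$ to the relation $u_{123}+u_{013}=u_{023}+u_{012}$. We obtain
$$
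 \theta_{0123}=q_0(u_{123})+q_0(u_{023})+q_0(u_{013})+q_0(u_{012}).
$$
By \eqref{eq:q}, the coboundary of the admissible 2-cochain $q_0(u_{012})$ is therefore $\theta+x\cup u$. So for $r=1$ we have $\int\theta=\int x\cup u=B_1(x,a)$.
\end{proof}

Suppose that a symmetric bilinear form $B$ on a finite $\F_2$-vector space satisfies $B(a,a)=B(x,a)$ for all $a$. Then
\begin{equation}\label{eq:linalg}
 \rk B\equiv B(x,x)\pmod2 .
\end{equation}
Indeed, modulo its radical the space is an orthogonal sum of lines and alternating planes, and $x$ is the sum of the generators of the lines.

\begin{lemma}\label{lem:bockstein}
The following congruences hold modulo 2.
\begin{enumerate}
\item $h(T/2T)\equiv\rk H^1_f(T)+\int\delta_Lx\cup x$.
\item $h(T/2T)\equiv h(W)+h(W^*)+\int y\cup\delta_Ty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Classes in $H^1_f(W)$ lift to cochains with values in $L$. Computing $B_1$ with such lifts shows that
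\begin{equation}\label{eq:B1}
 \textstyle B_1(a,a')=\int a\cup\delta_La'\qquad\text{for }a,a'\in H^1_f(W).
\end{equation}

(1) Let $D_r\subset H^2_f(T/2T)$ consist of the classes of the cocycles $u$ above, and let $D_0=0$. Replacing $a$ by $2a$ shows that $D_{r-1}\subset D_r$. As in any Bockstein spectral sequence, $a\mapsto u$ induces an isomorphism $Z_r/Z_{r+1}\simeq D_r/D_{r-1}$. Hence $\dim D_{r-1}$ is the codimension of $Z_r$ in $Z_1=H^1_f(T/2T)$. Moreover $D_{r-1}$ annihilates $Z_r$, because $B_r(a,2a')=B_r(2a',a)=0$. By Lemma \ref{lem:duality}(1) it is the full annihilator, and so the radical of $B_r$ is $Z_{r+1}$.

By Lemma \ref{lem:wu} and \eqref{eq:linalg}, the codimension of $\bigcap Z_r$ in $Z_1$ is thus
$$
 \textstyle\sum_r\rk B_r\equiv B_1(x,x)=\int\delta_Lx\cup x .
$$
The groups $H^1_f(T/2^rT)$ are finite, and $C_f(T)$ is the inverse limit of the surjective system $C_f(T/2^rT)$. Therefore $\bigcap Z_r=H^1_f(T)/2H^1_f(T)$. Since $H^0_f(T)=0$, we have $H^1_f(T)[2]\simeq H^0_f(T/2T)$. So $\bigcap Z_r$ has dimension $\rk H^1_f(T)+\dim H^0_f(T/2T)$, which proves (1).

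(2) The first extension in \eqref{eq:ext} gives $h(T/2T)=h(W)+h(W^*)-\rk\delta_T$. By Lemma \ref{lem:duality}(1), $\delta_T$ has the same rank as the form $B(a,a')=\int a\cup\delta_Ta'$ on $H^1_f(W^*)$. Lemma \ref{lem:wu} and \eqref{eq:B1} apply equally to $(L,2T,\frac12\omega)$. They show that $B$ is symmetric and that $B(a,a)=B(y,a)$. Now use \eqref{eq:linalg}.
\end{proof}

\subsection{Parity theorem}

For a real or 2-adic place $v$, put $k_v=\dim W_v^+$.

\begin{theorem}\label{thm:formula}
With $v$ running over the real and 2-adic places,
$$
 (-1)^{\rk_2(A/K)}\,w_{A/K}=(-1)^{\sum_vk_vn_v+\int\kappa}.
$$
\end{theorem}

\begin{proof}
Lemma \ref{lem:bockstein} and \eqref{eq:kappa} give $\rk H^1_f(T)\equiv h(W)+h(W^*)+\int\kappa$. Lemma \ref{lem:duality}(2) gives $h(W)+h(W^*)\equiv gr_\C+\sum k_vn_v$. Substitute these into \eqref{eq:goal}.
\end{proof}

\section{Main local theorem: the error term}\label{s:error}

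\begin{theorem}\label{thm:error}
There is a cochain $\eps\in C^2(\F_2)$ such that
\begin{enumerate}
\item $d\eps=\kappa$;
\item $\eps|_v$ is admissible for odd $v\in S$;
\item $\eps|_v$ is a cocycle with invariant $k_vn_v\in\F_2$ for real and 2-adic $v$.
\end{enumerate}
Consequently $\int\kappa=\sum_vk_vn_v$.
\end{theorem}

The last assertion follows from the others by Definition \ref{def:trace}. We construct $\eps$ and then check the three properties in turn.

\subsection{Construction}

Over $\F_2$, the trace of a product of two symmetric matrices is the dot product of their diagonals, because the other terms cancel in pairs. Let $b:W^*\to W$ and $c:W\to W^*$ be symmetric, with diagonals $x$ and $y$. Writing coordinates in dual bases as superscripts, we deduce that $\tr(bc)=\langle x,y\rangle$ and
\begin{equation}\label{eq:P}
 P(b,c):=\tr\wedge^2(bc)=\sum_{i<j}(b^{ij}+x^ix^j)(c^{ij}+y^iy^j).
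\end{equation}

Let $p_{01}:X_0\to X_1$ be the projection along $Y_1$. Modulo 2 it is the identity of $W$, so its determinant with respect to the two frames is a unit. Define $f\in C^1(\F_2)$ by
$$
 \det p_{01}\equiv(-1)^{f_{01}}\pmod4 .
$$
For $\xi\in X_0$ we have $\xi=p_{01}\xi+2\eta$, where $\eta\in Y_1$ reduces to $c_{01}\xi$. The projection of $\eta$ to $X_2$ reduces to $b_{12}c_{01}\xi$. Hence
\begin{equation}\label{eq:holonomy}
 p_{02}\equiv p_{12}p_{01}+2\,b_{12}c_{01}\pmod4 .
\end{equation}
Taking determinants, we find that $z=df$ is given by
$$
 z_{012}=\tr(b_{12}c_{01})=\langle x_{12},y_{01}\rangle .
$$
We define $\eps=\pi+\gamma$, where
$$
 \pi_{012}=P(b_{12},c_{01}),\qquad \gamma_{012}=f_{01}f_{12}+f_{02}z_{012}.
$$

\subsection{The coboundary}

The matrix $(b^{ij}+x^ix^j)$ is symmetric with zero diagonal, and so is $(c^{ij}+y^iy^j)$. Expanding \eqref{eq:P} therefore gives
\begin{align*}
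 P(b,c+c')&=P(b,c)+P(b,c')+\langle by',y\rangle+\langle x,y\rangle\langle x,y'\rangle,\\
 P(b+b',c)&=P(b,c)+P(b',c)+\langle x',cx\rangle+\langle x,y\rangle\langle x',y\rangle .
\end{align*}
Apply these to the two middle terms of
$$
 (d\pi)_{0123}=P(b_{23},c_{12})+P(b_{23},c_{01}+c_{12})+P(b_{12}+b_{23},c_{01})+P(b_{12},c_{01}).
$$
All the values of $P$ cancel, leaving
$$
 (d\pi)_{0123}=\kappa_{0123}+\langle x_{23},y_{01}\rangle(z_{123}+z_{012})
 =\kappa_{0123}+z_{013}z_{123}+z_{023}z_{012}.
$$
The second equality holds because $z_{013}+z_{012}=z_{023}+z_{123}=\langle x_{23},y_{01}\rangle$.

Let $\tilde f$ and $\tilde z$ be the lifts of $f$ and $z$ to $\{0,1\}\subset\Z$. Checking the eight values of $(f_{01},f_{12},f_{02})$ shows that $d\tilde f\equiv\tilde z+2\gamma\pmod4$. Thus $2\,d\gamma\equiv d\tilde z\pmod4$. The integers $\tilde z_{013}+\tilde z_{123}$ and $\tilde z_{023}+\tilde z_{012}$ have the same parity, so their difference $(d\tilde z)_{0123}$ is twice the difference of their binary carries. That is,
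$$
 (d\gamma)_{0123}=z_{013}z_{123}+z_{023}z_{012}.
$$
Hence $d\eps=\kappa$, which proves (1).

\subsection{Odd places}

Restrict all cochains to $G_v$. By Remark \ref{rmk:graded}, the maps $p_{01}$ and $b_{12}c_{01}$ preserve the filtrations at $v$. The determinant of the first and the characteristic polynomial of the second can therefore be computed on the graded pieces. So they depend only on the arguments modulo $I_v$. They determine $f$, $z$ and $\pi$, and so $\eps|_v$ factors through $(G_v/I_v)^3$. This proves (2).

\subsection{Real and 2-adic places}

Again restrict to $G_v$, and take coordinates from the frame chosen for $v$. As $U_v=U_v^\perp$, there is a set $J$ of $k_v$ indices such that $U_v$ is spanned by the $e_i$ with $i\in J$ and the $e'_j$ with $j\notin J$. Since $b$ and $c$ preserve the filtrations,
$$
 b^{ij}=0\quad\text{for }i,j\notin J,\qquad\qquad c^{ij}=0\quad\text{for }i,j\in J .
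$$
In particular $x$ is supported on $J$ and $y$ on its complement. Hence $z=0$, and \eqref{eq:P} becomes
$$
 \pi_{012}=\sum_{i\in J,\ j\notin J}b_{12}^{ij}c_{01}^{ij}=\tr(b_{12}c_{01}\,|\,W_v^+).
$$
This is a coboundary. Indeed, define $f^+$ in the same way as $f$, using $p_{01}:X_0\cap U_v\to X_1\cap U_v$. Restricting \eqref{eq:holonomy} to $X_0\cap U_v$ and taking determinants gives $\pi=df^+$.

So $\eps|_v$ is cohomologous to $f\cup f$. As $df=z=0$, the cocycle $f$ corresponds to the quadratic character $\sigma\mapsto(-1)^{f(1,\sigma)}$ of $G_v$. An element $\sigma\in I_v$ acts by $\chi(\sigma)$ on $U_v$ and trivially on $T/U_v$. The projection $X\to\sigma X$ thus has determinant $\chi(\sigma)^{-k_v}$. Since $\chi\bmod4$ is the character of $K_v(\sqrt{-1})$, it follows that $f$ is the Kummer class of $(-1)^{k_v}\alpha$, where $K_v(\sqrt\alpha)/K_v$ is unramified (trivial if $v$ is real). The invariant of $f\cup f$ is then given by the Hilbert symbol
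$$
 \bigl((-1)^{k_v}\alpha,(-1)^{k_v}\alpha\bigr)_v=\bigl((-1)^{k_v}\alpha,-1\bigr)_v=(-1,-1)_v^{k_v}=(-1)^{k_vn_v}.
$$
This proves (3), and with it Theorem \ref{thm:error}. \qed

\section{Global results}\label{s:global}

\begin{theorem}\label{thm:2parity}
Let $A$ be a semistable principally polarised abelian variety over a number field $K$, ordinary at all places above 2. If $A[2]$ has a Galois-stable maximal isotropic subgroup, then $(-1)^{\rk_2(A/K)}=w_{A/K}$.
\end{theorem}

\begin{proof}
Combine Theorems \ref{thm:formula} and \ref{thm:error}.
\end{proof}

Below we use that finiteness of $\sha[p^\infty]$ passes from a number field to its subfields. This holds because the group is cofinitely generated and the kernel of restriction is killed by the degree.

\begin{theorem}\label{thm:parity}
Let $A$ be a semistable principally polarised abelian variety over a number field $K$, ordinary at all places above 2, and let $F=K(A[2])$. If $\sha_{A/F}[p^\infty]$ is finite for every prime $p$ dividing $2[F:K]$, then $(-1)^{\rk(A/K)}=w_{A/K}$.
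\end{theorem}

\begin{proof}
Let $H\le\Gal(F/K)$ be a 2-group, and let $W$ be maximal among the $H$-stable isotropic subgroups of $A[2]$. If $W^\perp/W$ were non-zero, $H$ would fix a non-zero vector in it and $W$ could be enlarged. So $W=W^\perp$. Over $F^H$ the variety is still semistable and ordinary above 2, so Theorem \ref{thm:2parity} applies to it. As $\sha_{A/F^H}[2^\infty]$ is finite, the parity conjecture holds for $A/F^H$. Now apply Theorem \ref{thm:induction}.
\end{proof}

\begin{theorem}\label{thm:surfaces}
Let $A$ be a principally polarised abelian surface over a number field $K$, with $\sha_{A/K(A[2])}[p^\infty]$ finite for $p=2,3,5$. Suppose that either
\begin{itemize}
\item $A$ is the Jacobian of a semistable curve of genus 2 whose reduction at every place above 2 is good and ordinary, or
\item $A$ is semistable and is not the Jacobian of a curve of genus 2.
\end{itemize}
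Then $(-1)^{\rk(A/K)}=w_{A/K}$.
\end{theorem}

\begin{proof}
Let $F=K(A[2])$. In the first case $A$ is semistable and ordinary above 2, and $[F:K]$ divides $|\Sp_4(\F_2)|=2^4\cdot3^2\cdot5$. So Theorem \ref{thm:parity} applies.

In the second case, by Weil's classification \cite[Thm.\ 3.1]{GGR}, $A$ is a product of two elliptic curves over $K'=K$ or the Weil restriction of an elliptic curve over a quadratic extension $K'$. Ranks and root numbers are compatible with both constructions, so it suffices to treat each such curve $\mathcal E/K'$. We have $K'(\mathcal E[2])\subset F$, and $\mathcal E$ is a direct factor of $A$ over $F$. Hence the 2- and 3-primary parts of $\sha_{\mathcal E/K'(\mathcal E[2])}$ are finite. By \cite[Thm.\ 1.2]{DD11}, every elliptic curve with this property satisfies the parity conjecture.
\end{proof}

\appendix

\section{Reduction to 2-groups}\label{s:appendix}

The theorem below and the method of proof are due to T.~and V.~Dokchitser \cite[App.\ B]{DM}. We deduce it from their earlier theorem on regulator constants, which we first recall.

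Let $F/K$ be a Galois extension of number fields with group $\Gamma$. Let $\Theta=\sum n_iH_i$ be a formal sum of subgroups with $\sum n_i\Ind_{H_i}^\Gamma\triv=0$. For a self-dual $\Q_p\Gamma$-module $V$ with a non-degenerate invariant pairing $(\,,)$, put
$$
 \mathcal C_\Theta(V)=\prod\nolimits_i\det\bigl(\tfrac1{|H_i|}(\,,)\,\big|\,V^{H_i}\bigr)^{n_i}\in\Q_p^\times/\Q_p^{\times2}.
$$
This is independent of the pairing and multiplicative in direct sums. Fix an isomorphism $\bar\Q_p\simeq\C$. For an abelian variety $A/K$ and a self-dual complex representation $\tau$ of $\Gamma$, write $w(A/K,\tau)$ for the twisted root number and put
$$
 \Phi(\tau)=(-1)^{\langle\tau,A(F)\otimes\C\rangle}\,w(A/K,\tau).
$$
The following is a special case of \cite[Thm.\ 1.6(b)]{DD09}.
\begin{itemize}
\item[(R)] Let $A/K$ be semistable and principally polarised, and let $p$ be an odd prime with $\sha_{A/F}[p^\infty]$ finite. If $\langle\tau,V\rangle\equiv\ord_p\mathcal C_\Theta(V)\pmod2$ for all self-dual $\Q_p\Gamma$-modules $V$, then $\Phi(\tau)=1$.
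\end{itemize}

\begin{theorem}\label{thm:induction}
Let $A/K$ be semistable and principally polarised, with $\sha_{A/F}[p^\infty]$ finite for each odd prime $p$ dividing $|\Gamma|$. Suppose that $A$ satisfies the parity conjecture over the fixed field of every 2-subgroup of $\Gamma$. Then it does so over $K$.
\end{theorem}

\begin{proof}
By the formal properties of root numbers \cite[App.\ A]{DD09}, $\Phi$ is multiplicative in direct sums and equals 1 on the sum of a representation and its dual. Moreover $\Phi(\Ind_H^\Gamma\triv)=1$ if and only if the parity conjecture holds over $F^H$. We must show that $\Phi(\triv)=1$.

We may assume that $\Gamma$ is not a 2-group and, by induction on $|\Gamma|$, that $\Phi(\Ind_H^\Gamma\triv)=1$ for all proper subgroups $H$. By Solomon's induction theorem, $\triv$ is an integral combination of the $\Ind_H^\Gamma\triv$ with $H$ of the form $N\rtimes Q$, where $Q$ has prime-power order and $N$ is cyclic of coprime order. So we may assume that $\Gamma$ itself has this form.

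Then $\Gamma$ has a quotient $\bar\Gamma=C_p\rtimes C_m$ with $p$ an odd prime, $m$ a power of 2 and the action faithful. Indeed, if $Q$ is non-trivial of odd order, take a quotient $C_p$ of $Q$. Otherwise take a quotient $C_p$ of $N$, and divide $Q$ by the kernel of its action on it.

Write $\Ind_{C_m}^{\bar\Gamma}\triv=\triv\oplus\rho$. We know that $\Phi(\triv\oplus\rho)=1$, so it is enough to prove that $\Phi(\rho)=1$. If $m=1$, then $\rho$ is the sum of a representation and its dual, and we are done.

Let $m$ be even, and let $\nu$ be the character of $\bar\Gamma$ of order 2. Now $\rho$ is a sum of distinct self-dual irreducible representations $\rho_i$, induced from $C_p$. Every self-dual $\Q_p\bar\Gamma$-module is a sum of copies of $\triv$, $\nu$, $\rho$ and $\psi\oplus\psi^{-1}$, where $\psi$ is a character of $C_m$ with $\psi^2\ne\triv$. Take
$$
 \Theta=\{1\}-C_p-m\,C_m+m\,\bar\Gamma .
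$$
The last two terms contribute squares to $\mathcal C_\Theta$. So $\mathcal C_\Theta(V)=p^{\dim V}$ if $C_p$ acts trivially on $V$. Also $\rho^{C_p}=0$, so $\mathcal C_\Theta(\rho)$ is the determinant of the standard form on the sum-zero hyperplane of $\Q_p^{\,p}$, which is $p$. Thus (R), applied to the extension with group $\bar\Gamma$, gives $\Phi(\triv\oplus\nu\oplus\rho_i)=1$ for each $i$. Finally $\Phi(\triv\oplus\nu)=1$, as $\triv\oplus\nu$ is induced from the trivial character of a subgroup of index 2. Hence $\Phi(\rho_i)=1$ for all $i$, and $\Phi(\rho)=1$.
\end{proof}

\begin{thebibliography}{CFKS}

\bibitem[Bro]{Bro} W. Browder, \emph{Remark on the Poincar\'e duality theorem}, Proc. Amer. Math. Soc. 13 (1962), 927--930.

\bibitem[CFKS]{CFKS} J. Coates, T. Fukaya, K. Kato, R. Sujatha, \emph{Root numbers, Selmer groups, and non-commutative Iwasawa theory}, J. Algebraic Geom. 19 (2010), 19--97.

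\bibitem[DD09]{DD09} T. Dokchitser, V. Dokchitser, \emph{Regulator constants and the parity conjecture}, Invent. Math. 178 (2009), 23--71.

\bibitem[DD11]{DD11} T. Dokchitser, V. Dokchitser, \emph{Root numbers and parity of ranks of elliptic curves}, J. reine angew. Math. 658 (2011), 39--64.

\bibitem[DM]{DM} V. Dokchitser, C. Maistret, \emph{On the parity conjecture for abelian surfaces}, with appendices by A. Morgan and by T. and V. Dokchitser, arXiv:1911.04626.

\bibitem[Geh]{Geh} T. Gehrunger, \emph{The parity conjecture for semistable genus-2 Jacobians}, arXiv:2612.48326.

\bibitem[GGR]{GGR} J. Gonz\'alez, J. Gu\`ardia, V. Rotger, \emph{Abelian surfaces of $\mathrm{GL}_2$-type as Jacobians of curves}, Acta Arith. 116 (2005), 263--287.

\bibitem[LMP]{LMP} G. Lusztig, J. Milnor, F. P. Peterson, \emph{Semi-characteristics and cobordism}, Topology 8 (1969), 357--359.

\bibitem[Mil]{Mil} J. S. Milne, \emph{Arithmetic duality theorems}, 2nd ed., 2006.

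\bibitem[Mor]{Mor} A. Morgan, \emph{Quadratic twists of abelian varieties and disparity in Selmer ranks}, Algebra Number Theory 13 (2019); arXiv:1706.06063.

\bibitem[MS]{MS} A. Morgan, A. Smith, \emph{The Cassels--Tate pairing for finite Galois modules}, arXiv:2103.08530.

\bibitem[Nek]{Nek} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[PR]{PR} B. Poonen, E. Rains, \emph{Self cup products and the theta characteristic torsor}, Math. Res. Lett. 18 (2011), 1305--1318.

\bibitem[PS]{PS} B. Poonen, M. Stoll, \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. 150 (1999), 1109--1149.

\bibitem[SGA7]{SGA7} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.

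\end{thebibliography}

\end{document}
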